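\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title{Splitting and Lumping of Markov Chains:\\
Williams' Problem over Subfields of the Reals}
\author{Claude}
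\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when two primitive matrices over a subfield $F$ of the reals are
strong shift equivalent over $F_+$. For Markov chains, this asks when two chains
are linked by finitely many state splittings and lumpings. We first show that
every power of zero trace carries an obstruction with values in the K\"ahler
differentials of $F$. It refutes Williams' conjecture over $\R_+$: in an explicit
family of similar primitive $3\times3$ matrices, $A(s)$ and $A(s')$ are strong
shift equivalent exactly when $s-s'$ is algebraic. We then prove that, beyond
shift equivalence, there is no other obstruction. Consequently, Williams'
conjecture holds for all primitive matrices over $F_+$ if and only if $F$ is
algebraic over $\Q$.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{state splitting} of a transition matrix $P$ on $\mathcal X$ is a
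transition matrix on a larger space $\mathcal Y$ of the form
\[
P'(y,y')=P(\kappa(y),\kappa(y'))\,\Lambda(\kappa(y),y'),
\]
where $\kappa\colon\mathcal Y\to\mathcal X$ is onto and $\Lambda(x,\cdot)$ is a
distribution on each fibre of $\kappa$. It is a Markov embedding in the sense of
Wolfer and Watanabe \cite{WW}, and lumping by $\kappa$ undoes it. Writing $S$ for
the zero-one matrix of $\kappa$, we have $P=RS$ and $P'=SR$ for a stochastic $R$.

Williams \cite{Wi} called two square matrices \emph{strong shift equivalent} over
a semiring when they are joined by finitely many steps $RS\leftrightarrow SR$,
with rectangular factors over that semiring. He also introduced the weaker and
more tractable relation of shift equivalence, and the statement that the two
coincide became known as Williams' conjecture. Let $F$ be a subfield of $\R$ and
$F_+$ its nonnegative part. Two primitive matrices are shift equivalent over $F_+$
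exactly when the nonsingular parts of their Jordan forms agree
\cite[Section~2]{BKR}. Two questions follow.
\begin{enumerate}
\item[(Q1)] Are shift equivalent primitive matrices over $F_+$ strong shift
equivalent over $F_+$?
\item[(Q2)] If not, what else must be checked?
\end{enumerate}
We answer both for every $F$. The difficulty lies with matrices of zero trace.
Their missing short cycles force zeros into every factor of every step, and we
will see that these zeros constrain the arithmetic of the remaining entries.

Our construction of equivalences has a parallel in the viewpoint of \cite{WW}. There,
an embedding is a right inverse of lumping with free parameters, and a lumpable
matrix has separate coordinates for its base chain and for its fibres. We embed
both matrices in a common larger state space and move two loosely analogous parts separately.
The base keeps the Perron root and the short cycles. The fibres hold the rest of
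the spectrum, and there one matrix can be exchanged continuously for the other.

\subsection{Related work}

Over $\Z_+$, strong shift equivalence is conjugacy of shifts of finite type
\cite{Wi}. Kim and Roush \cite{KR} disproved Williams' conjecture for primitive
integer matrices. Wagoner \cite{Wa} found a second obstruction, with values in
$K_2$ of the dual numbers over $\Z$. Both arguments need vanishing traces, and
their invariants are torsion. See \cite{BS2} for a survey and \cite{Je} for
recent computations.

The problem over dense subrings was studied by Kim and Roush, and is presented in
\cite{BKR} as a probe into the integer case. The strongest results we know over
fields are those of \cite{BKR}. They answer (Q1) for eventual rank one. They show
that positive matrices on a path of positive shift equivalent matrices are strong
shift equivalent over $\R_+$. They also show, extending a theorem of
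Chuysurichay, that the positive matrices in one similarity class fall into
finitely many strong shift equivalence classes. That paper points to a failure of
the conjecture over a dense subring, but we know of no earlier primitive
counterexample over a field. For positive rational matrices, (Q1) is
\cite[Conjecture~5.1]{Bo}. In that case our obstruction is vacuous and
Theorem~\ref{thm:complete} applies with no condition. Our subject is the zero
trace regime, whose interest is stressed in \cite{BS1}, and where the answer
depends on the field.

Several tools are borrowed. Polynomial presentations and their link with
$K$-theory come from \cite{BW,Wa}, and power series methods from \cite{KOR}.
Following a path by small moves is the method of \cite{BKR}. Hiding a signed
perturbation under a large nonnegative submatrix goes back to \cite{BH}.
Fractional powers of $\det(I-tA)$ appear in \cite{La}. Lemma~\ref{lem:factor} is a
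variant of Nummelin's splitting \cite{Nu}, and the substitution
$t\mapsto\sigma t$ in Lemma~\ref{lem:small} is the dilation device of Quillen and
Suslin.

\section{Summary of the main contributions}

We write $A\approx B$ for strong shift equivalence over $F_+$. Let
$\Omega=\Omega^1_{F/\Q}$ be the $F$-vector space of K\"ahler differentials. It is
generated by symbols $da$, $a\in F$, subject to $d(a+b)=da+db$ and
$d(ab)=a\,db+b\,da$. We have $da=0$ if and only if $a$ is algebraic. We apply $d$
to matrices entry by entry.

\begin{definition}
A \emph{frame} of a square matrix $A$ over $F$ is an invertible $G$ over $F$ with
$G^{-1}AG=A_\circ\oplus T$, where the \emph{core} $A_\circ$ is invertible and $T$
is strictly upper triangular. We set
\[
\theta_k(A,G)=\tr\bigl(A^k\,dG\,G^{-1}\bigr)\in\Omega,
\qquad \Gap(A)=\{k\ge1:\tr A^k=0\}.
\]
Two matrices $A,B$ are \emph{matched} when they have frames $G,H$ with the same
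core and $\theta_k(A,G)=\theta_k(B,H)$ for all $k\in\Gap(A)$.
\end{definition}

For a primitive matrix, $\Gap(A)$ is finite. Having frames with the same core is
shift equivalence.

\subsection{Contribution 1: Identify a differential obstruction}

\begin{theorem}\label{thm:obstruction}
If $A\approx B$, then $A$ and $B$ are matched.
\end{theorem}

The obstruction is already present in size three. For $1\le s\le2$, put
$q=s(s-1)$ and
\[
A(s)=\begin{pmatrix}0&1&1/s\\ s(7-q)-6&0&1\\ 6s-q(7-q)&q&0\end{pmatrix}.
\]

\begin{theorem}\label{thm:example}
The matrices $A(s)$ are primitive, with eigenvalues $3,-1,-2$. For
$s,s'\in F\cap[1,2]$, we have $A(s)\approx A(s')$ if and only if $s-s'$ is
algebraic.
\end{theorem}

Thus $A(\sqrt2)$ is strong shift equivalent to $A(1)$ over $\R_+$, and $A(\pi/2)$
is not. One similarity class contains a continuum of classes, so the finiteness
theorem of \cite{BKR} fails for primitive matrices.

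\subsection{Contribution 2: Show that the obstruction is complete}

\begin{theorem}\label{thm:complete}
If two primitive matrices $A,B$ over $F_+$ are matched, then $A\approx B$.
\end{theorem}

\begin{corollary}\label{cor:dichotomy}
Shift equivalence implies strong shift equivalence for all primitive matrices
over $F_+$ if and only if $F$ is algebraic over $\Q$.
\end{corollary}

\begin{proof}
If $F$ is algebraic, then $\Omega=0$. Otherwise $F\cap[1,2]$ contains a
transcendental $s$, and we compare $A(s)$ with $A(1)$.
\end{proof}

\subsection{Applications}

\subsubsection{Markov chains}
For primitive stochastic matrices, $\approx$ over $\R_+$ is generated by state
splittings and their time reversals. Indeed, in a sequence of steps we may discard
the states lying on no cycle and rescale by Perron vectors, which makes all
factors stochastic. For one step, consider the chain on the pairs $(x,y)$ with
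$R(x,y)>0$ and transitions $S(y,x')R(x',y')$. It is a splitting of $SR$, and its
time reversal is a splitting of the time reversal of $RS$. Our theorems therefore
classify irreducible aperiodic chains under these operations. By
Theorem~\ref{thm:example}, no real-valued Borel function is a complete invariant.
On the stochastic normalizations of $A(s)$, such a function would be invariant
under rational translations of $s$, hence constant almost everywhere, while the
classes are countable.

\subsubsection{Shifts of finite type}
Let $A,B$ be primitive integer matrices that are shift equivalent over $\Q$.
Clearing denominators in Corollary~\ref{cor:dichotomy} shows that $cA$ and $cB$
are strong shift equivalent over $\Z_+$ for some integer $c\ge1$. The two shifts
thus become conjugate after a product with one full shift. This applies to the
counterexamples of \cite{KR,Wa}.

\subsection{Outline}
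Section~\ref{sec:prelim} introduces polynomial matrices and the differential of
an equivalence. Section~\ref{sec:obstruction} treats the obstruction and the
example. Section~\ref{sec:short} makes the short cycles of two matched matrices
agree. Section~\ref{sec:deform} deforms the long cycles and proves
Theorem~\ref{thm:complete}. Technical proofs are collected in
Section~\ref{sec:proofs}. We do not classify imprimitive matrices, nor matrices
over subrings that are not fields.

\section{Notation and preliminaries}\label{sec:prelim}

We write $\one$ for the all-ones column, $e_i$ for the unit columns, $E_{ij}$ for
the matrix units, and $e_{ij}(p)=I+pE_{ij}$ for $i\ne j$. The spectral radius is
$\spr$. Inequalities between matrices of power series hold coefficient by
coefficient, and $X_{\le K}$ is the truncation of $X$ at degree $K$.

\subsection{Polynomial matrices and elementary moves}

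A \emph{polynomial matrix} is a square matrix over $tF[t]$. When $A\ge0$, we read
a monomial $ct^k$ of $A_{ij}$ as an edge from $i$ to $j$ of length $k$ and weight
$c$. Subdividing it into $k$ unit edges, the first of weight $c$ and the others
of weight one, gives a constant matrix $A^\sharp$. It satisfies
$\det(I-A)=\det(I-tA^\sharp)$. We write $A\approx B$ when
$A^\sharp\approx B^\sharp$, and identify a constant matrix $A$ with $tA$.

\begin{lemma}\label{lem:moves}
The following moves on a nonnegative polynomial matrix $A$ preserve
nonnegativity and the class of $A$.
\begin{enumerate}
\item[(M1)] \emph{Splitting.} For a column $0\le C\le Ae_i$ and
$A'=A-Ce_i^\top$, replace $A$ by
$\left(\begin{smallmatrix}A'&C\\ e_i^\top A'&C_i\end{smallmatrix}\right)$.
\item[(M2)] \emph{Sliding.} For $i\neq j$ and $0\le p\le A_{ij}$, multiply $I-A$
by $e_{ij}(p)$ on the left or on the right.
\item[(M3)] \emph{Scaling.} Conjugate by a positive diagonal matrix over $F$.
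\item[(M4)] \emph{Deletion.} Remove a state whose column is zero.
\end{enumerate}
\end{lemma}
\begin{proof}See Section~\ref{pf:moves}.\end{proof}

A left slide replaces the edge $p$ by its concatenations with the edges leaving
$j$. The lengths of closed paths in $A$ are the $k$ with $\tr(A^\sharp)^k>0$, so
no move changes them.

\subsection{Equivalences and their differentials}

Let $D=t\,\partial/\partial t$, and let $d$ act on the coefficients of power
series. For $g,h\in GL(F[[t]])$, padded by identity blocks as needed, set
\[
c(g,h)=\tr\bigl(g^{-1}dg\;Dh\,h^{-1}\bigr)\in t\,\Omega[[t]].
\]
The Leibniz rule gives $c(g,h)+c(gh,l)=c(g,hl)+c(h,l)$. Hence
$(g,\alpha)(h,\beta)=(gh,\alpha+\beta+c(g,h))$ defines a central extension, which
can be reduced modulo any $t^m$. We have $c(g,h)=0$ in each of three cases: $h$ is
constant; $g$ has rational coefficients; or, in some ordering of the indices, both
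are upper triangular and one is unipotent. By the last case,
$x_{ij}(p)\mapsto(e_{ij}(p),0)$ defines a homomorphism $u\mapsto\hat u$ on the
Steinberg group $\St(F[t])$ \cite{Mi}.

\begin{definition}
An \emph{equivalence} from a polynomial matrix $A$ to $B$ is a pair
$u,v\in\St(F[t])$ with $\hat u\,(I-A,0)\,\hat v=(I-B,\omega)$. We call
$\omega=\sum_k\omega_kt^k$ its \emph{differential}.
\end{definition}

Differentials add under composition and change sign under inversion.

\begin{lemma}\label{lem:diff}
The following are realized by equivalences.
\begin{enumerate}
\item[(i)] The passage from $tA$ to $tB$, given frames $G,H$ with the same core,
with $\omega_k=\theta_k(A,G)-\theta_k(B,H)$.
\item[(ii)] A splitting, with $\omega=0$.
\item[(iii)] A left slide of one edge, with $\omega_k=0$ unless that edge lies on
a closed path of length $k$.
\item[(iv)] A scaling of state $i$ by $a>0$, with
$\omega=\frac{da}{a}\,\bigl(DA\,(I-A)^{-1}\bigr)_{ii}$.
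\end{enumerate}
In particular, (ii)--(iv) have $\omega_k=0$ for $k\in\Gap(A^\sharp)$.
\end{lemma}
\begin{proof}See Section~\ref{pf:diff}.\end{proof}

\section{The differential obstruction}\label{sec:obstruction}

\subsection{Invariance}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
We first show that $\theta_k$ does not depend on the nilpotent part of a frame.
Replacing $G$ by $G(I\oplus g)$ adds $\tr(T^k\,dg\,g^{-1})$, where $T$ and
$T'=g^{-1}Tg$ are both strictly upper triangular. Take a Bruhat decomposition
$g=b_1wb_2$, with $b_1,b_2$ upper triangular and $w$ a permutation matrix. The
added term is
$\tr(T^k\,db_1\,b_1^{-1})+\tr(T'^k\,b_2^{-1}db_2)=0$.

Now let $A=RS$ and $B=SR$, and let $G$ be a frame of $A$. The map $R$ carries the
eventual range of $B$ isomorphically onto that of $A$. Pull back through $R$ the
columns of $G$ that span the latter. On the sum of the two generalized kernels,
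the operator $\left(\begin{smallmatrix}0&R\\S&0\end{smallmatrix}\right)$ is
nilpotent, and the kernels of its powers split along the two summands. It is
therefore strictly triangular in a basis made of vectors from the summands.

These choices give a frame $H$ of $B$ with the same core, and change only the
nilpotent part of $G$. They also give
\[
R'=G^{-1}RH=I\oplus R'',\qquad S'=H^{-1}SG=A_\circ\oplus S'',
\]
where the supports of $R''$ and $S''$ form no cycle. Hence
$\tr(dR'\,S'(R'S')^{k-1})=0$. Differentiating $R=GR'H^{-1}$, we obtain
\begin{equation}\label{eq:step}
\theta_k(A,G)-\theta_k(B,H)=\tr\bigl(dR\,S(RS)^{k-1}\bigr).
\end{equation}
Suppose that $R,S\ge0$ and $\tr A^k=0$. Every monomial in the expansion of
$\tr(RS)^k$ then has a zero factor. Since $d0=0$, every term on the right of
\eqref{eq:step} vanishes. The set $\Gap$ is constant along a sequence of steps,
so induction concludes.
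\end{proof}

\subsection{A family of three-state chains}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
We have $s(7-q)-6=1+(s-1)(7-s^2)>0$. Also
$6s-q(7-q)=s\,(6-(s-1)(7-q))>0$, because $(s-1)(7-q)$ increases from $0$ to $5$.
There are cycles of lengths two and three, so $A(s)$ is primitive. Its
characteristic polynomial is $x^3-7x-6$, whence $\Gap=\{1\}$.

The matrix $K$ with rows $e_1^\top A(s)^j$, $j=0,1,2$, and its inverse are
\[
K=\begin{pmatrix}1&0&0\\0&1&1/s\\7-q&s-1&1\end{pmatrix},\qquad
K^{-1}=\begin{pmatrix}1&0&0\\7-q&s&-1\\-s(7-q)&-q&s\end{pmatrix}.
\]
Thus $K^{-1}$ is a frame whose core is the companion matrix
$C=\left(\begin{smallmatrix}0&1&0\\0&0&1\\6&7&0\end{smallmatrix}\right)$. With
$X=dK\,K^{-1}$, whose first row is zero,
\[
-\theta_1(A(s),K^{-1})=\tr(CX)=X_{21}+X_{32}+7X_{23}
=\Bigl(\frac{7-q}{s}+s-\frac7s\Bigr)ds=ds .
\]
Conjugating a common core changes both values of $\theta_1$ equally, so we may
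keep the core $C$. The remaining freedom is to multiply a frame by an invertible
matrix commuting with $C$. As $C$ is diagonalizable over $\Q$, this adds
$3\frac{da_1}{a_1}-\frac{da_2}{a_2}-2\frac{da_3}{a_3}$ with $a_i\in F^\times$.
Hence $A(s)$ and $A(s')$ are matched if and only if $d(s-s')=da/a$ for some
$a\in F^\times$.

Suppose that $db=da/a\ne0$. Then $\Q(a,b)$ has transcendence degree one, and the
identity holds in this function field. But $da/a$ has a nonzero residue at a zero
of $a$, and $db$ has none. So the condition is $d(s-s')=0$.
Theorem~\ref{thm:obstruction} gives one direction of the claim. The other follows
from Theorem~\ref{thm:complete}, whose proof does not use this example.
\end{proof}

\section{Matching the short cycles}\label{sec:short}

From now on, $A$ and $B$ are primitive and matched. Let $\lambda$ be their Perron
root and $f=\det(I-tA)=\det(I-tB)$. Fix $m\ge4$ such that $A^k$ and $B^k$ have
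only positive entries for $k\ge m$. In any size, put
\[
\Theta=(t^m+t^{m+1}+\dots+t^{3m})\,\one\one^\top .
\]
A nonnegative matrix is \emph{full} when it dominates a positive multiple of
$\Theta$.

\subsection{A common normal form}

\begin{proposition}\label{prop:normal}
There are full polynomial matrices $A_1\approx A$ and $B_1\approx B$ of the same
size $n\ge2$, and a diagonal matrix $L$ of degree less than $m$, such that
$A_1\equiv B_1\equiv L\pmod{t^m}$. Moreover, some equivalence from $A_1$ to $B_1$
has $\omega\equiv0\pmod{t^m}$.
\end{proposition}

\begin{proof}
We apply moves to both matrices and update the equivalence of
Lemma~\ref{lem:diff}(i). Throughout, $\omega_k=0$ for $k\in\Gap(A)$.

Split states in half until the sizes agree, and then split every state once more.
Each state now has a twin. So for all $i,j$ and $m\le k\le3m$, some path of length
$k$ from $i$ to $j$ avoids $i$ in its interior. Sliding half of an edge repeatedly
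along this path creates an edge of length $k$ from $i$ to $j$ and removes no edge.
We may thus assume that both matrices are full.

Choose $0<\eps<1$ with $\eps\sum_{j<m}\tr A^j<\tr A^k$ for all $k<m$ outside
$\Gap(A)$. We arrange the following by induction on $k\le m$, the case $k=1$ being
trivial. Both matrices are full and congruent modulo $t^k$ to one diagonal matrix.
Its nonzero entries are monomials $\alpha_it^{k_i}$ with $k_i<k$ and
$\alpha_i\le\eps$. Finally, $\omega_j=0$ for $j<k$.

Assume this for some $k<m$. Both matrices have the following property.
\begin{equation}\label{eq:P}
\text{Every closed path that visits two distinct states has length greater than }k.
\end{equation}
Let $\tau$ be the sum of the coefficients of $t^k$ on the diagonal. Counting closed
paths gives
\[
\tr A^k=k\tau+\sum_{i\,:\,k_i\mid k}k_i\,\alpha_i^{k/k_i},
\]
so $\tau$ is the same for both matrices. The last sum is at most
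$\eps\sum_{j<k}\tr A^j$. Hence either $k\in\Gap(A)$ and $\tau=\omega_k=0$, or
$\tau>0$.

If $\tau>0$, write $-\omega_k=k\sum_j\beta_j\,da_j/a_j$ with $a_j>0$, $\beta_j>0$
and $\sum_j\beta_j<\tau$. This is possible because the forms $da/a$ span $\Omega$,
and replacing $a$ by an integer power divides its coefficient by that integer. We
now have three partitions of $\tau$: the two lists of diagonal coefficients, and
the list $(\beta_1,\beta_2,\dots,\tau-\sum_j\beta_j)$. Take a common refinement
into pieces of size at most $\eps$. In each matrix, and for each piece $\alpha$ in
turn, split the state $i$ to which it belongs, with
\[
C=\alpha t^ke_i+\eta\,(t^m+\dots+t^{3m})\one .
\]
For small $\eta>0$ the result is full. Modulo $t^{k+1}$ the two diagonals now
agree, and each new state has the single loop $\alpha t^k$. Off-diagonal edges
shorter than $k$ start at new states, and edges entering new states have length at
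least $k$. So \eqref{eq:P} still holds.

In either case, remove all off-diagonal edges of length $1,2,\dots,k$, in this
order, by left slides. These slides create only longer edges, and they preserve
fullness and \eqref{eq:P}. By \eqref{eq:P} and Lemma~\ref{lem:diff}(iii), they
change neither the diagonal nor $\omega$ modulo $t^{k+1}$. Finally, in the second
matrix, scale by $a_j$ every new state whose piece lies in $\beta_j$. By
Lemma~\ref{lem:diff}(iv), this adds $k\,t^k\sum_j\beta_j\,da_j/a_j$ to $\omega$
modulo $t^{k+1}$. The induction is complete.
\end{proof}

\subsection{Reduction to a congruence subgroup}

Let $\Gamma_r$ be the normal closure, in the elementary group $E_r(F[t])$, of the
matrices $e_{ij}(p)$ with $p\in t^mF[t]$. We use one result from $K$-theory.

\begin{theorem}[Graham \cite{Gr}, Bloch \cite{Bl}]\label{thm:K2}
For a field $F$ of characteristic zero,
$K_2(F[t]/(t^m))\cong K_2(F)\oplus\bigoplus_{k=1}^{m-1}\Omega$. The element
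$\beta\,da/a$ of the $k$th copy of $\Omega$ corresponds to the symbol
$\{a,\exp(\beta t^k)\}$.
\end{theorem}

The matrices $A_1(1/\lambda)$ and $B_1(1/\lambda)$ are positive with spectral
radius one. Let $h_A,h_B$ be their positive right eigenvectors, padded by zeros.

\begin{proposition}\label{prop:congruence}
For large $r$ there are $U,V\in\Gamma_r$ with
$U\,((I-A_1)\oplus I)\,V=(I-B_1)\oplus I$ and
$V(1/\lambda)\,h_B\in\R_{>0}\,h_A$.
\end{proposition}

\begin{proof}
Let $(u,v)$ be the equivalence of Proposition~\ref{prop:normal}. Its right factor
sends $h_B$ to a nonzero multiple of $h_A$. Multiplying both factors by $-I$ in
even size does not change $\omega$, so we may assume the multiple is positive.

Let $M=(I-B_1)\oplus I$. The Euclidean algorithm gives $M=g_1\Delta g_2$, with
$g_1,g_2$ elementary and $\Delta$ diagonal of determinant $f$. We use the same
letters for lifts of $g_1,g_2$ to the Steinberg group. Since $f(0)=1$, there is a
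word $w$ in generators $x_{ij}(p)$ with $f\mid p$ that equals $g_1^{-1}ug_1$ in
$\St(F[t]/(t^m))$. Form $w'$ by replacing each such $p$ with
$p\Delta_j/\Delta_i$. Then $\hat w(\Delta,0)=(\Delta,0)\hat w'$, so we may replace
$(u,v)$ by
\[
(g_1w^{-1}g_1^{-1}u,\ v\,g_2^{-1}w'g_2)\]
without changing $\omega$. The extra right factor has the form
$M^{-1}(I+fX)M=I+\adj(M)XM$, so it fixes $h_B$ at $t=1/\lambda$.

Now $u$ is trivial in $\St(F[t]/(t^m))$. As $A_1\equiv B_1$ and $\omega\equiv0$,
we get $\hat v\equiv(I,0)$ modulo $t^m$. Thus $v$ reduces to an element of
$K_2(F[t]/(t^m))$ that is killed by $v\mapsto\hat v$. A symbol $\{a,b\}$ is the
commutator of lifts of $\diag(a,a^{-1},1)$ and $\diag(b,1,b^{-1})$, so its image
is $\frac{da}{a}\frac{Db}{b}-\frac{db}{b}\frac{Da}{a}$. This map vanishes on
$K_2(F)$ and is multiplication by $kt^k$ on the $k$th summand of
Theorem~\ref{thm:K2}. Hence $v$ reduces to an element of $K_2(F)$. Dividing by
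that element does not change the matrix of $v$.

Both words now lie in the kernel of $\St(F[t])\to\St(F[t]/(t^m))$. This kernel is
the normal closure of the $x_{ij}(p)$ with $p\in t^mF[t]$ \cite[Section~6]{Mi}.
\end{proof}

\section{Deforming the long cycles}\label{sec:deform}

Real power series are from now on expanded and evaluated in the variable
$z=\lambda t$. For $\varrho>1$, let $W$ be the real Banach algebra with norm
$\|\sum a_kz^k\|=\sum|a_k|\varrho^k$. The norm of a matrix is the sum of the norms
of its entries. The ring $F[t]$ is dense in $W$. We always take $\varrho$ so close
to one that $f/(1-z)$ is a unit of $W$.

\subsection{Base and fibres}

The entries of $L(1)$ are less than one, since $A_1(1)$ is positive with spectral
radius one. Choose a rational $\eps_0>0$ such that $A_1,B_1\ge L+2\eps_0\Theta$
and such that $P_0=L+\eps_0\Theta$ has row sums less than one at $z=1$.

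\begin{lemma}\label{lem:factor}
There are nonnegative matrices $P_A,P_B,N_A,N_B$ of power series, converging
beyond $|z|=1$, with
\[
I-A_1=(I-P_A)(I-N_A),\qquad I-B_1=(I-P_B)(I-N_B).
\]
They satisfy $P_A,P_B\ge P_0$ and $\spr N_A(1),\spr N_B(1)<1$. Modulo $t^m$, we
have $P_A\equiv P_B\equiv L$ and $N_A\equiv N_B\equiv0$. The determinant of $I-P$
is the same for all convex combinations $P$ of $P_A$ and $P_B$.
\end{lemma}
\begin{proof}See Section~\ref{pf:factor}.\end{proof}

We now make room for the fibres by an embedding. Take $\ell\ge3$ with
$\ell n\ge r$, and a rational $\eps_1>0$ with $(\ell-1)\eps_1\le\eps_0$. Let $A_2$
be the matrix with $\ell$ identical block rows
\[
\bigl(A_1-(\ell-1)\eps_1\Theta,\ \eps_1\Theta,\ \dots,\ \eps_1\Theta\bigr),
\]
and define $B_2$ in the same way. These matrices are full, and repeated splitting
gives $A_2\approx A$ and $B_2\approx B$. Modulo $t^m$, both are congruent to the
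matrix $L_2$ whose block rows are $(L,0,\dots,0)$.

Let $g$ be the elementary matrix that adds the first block row to the others. Then
\[
I-A_2=g\begin{pmatrix}I&-\eps_1(\Theta,\dots,\Theta)\\0&I\end{pmatrix}
\bigl((I-A_1)\oplus I\bigr)\,g^{-1},
\]
with the same outer factors for $B_2$. Write $\Gamma=\Gamma_{\ell n}$. By
normality, Proposition~\ref{prop:congruence} yields $U_*,V_*\in\Gamma$ with
\begin{equation}\label{eq:algebraic}
U_*(I-A_2)V_*=I-B_2 .
\end{equation}
At $z=1$, the matrix $V_*$ maps the Perron ray of $B_2(1)$ to that of $A_2(1)$.

For a matrix $X$, let $X^\circ$ be $X$ with state $1$ deleted.

\begin{proposition}\label{prop:path}
For some $\varrho>1$, there is a continuous path $(\cA_s)_{0\le s\le1}$ of
nonnegative matrices over $W$ from $A_2$ to $B_2$ such that
\[
\cA_s\equiv L_2\ (\mathrm{mod}\ t^m),\quad \det(I-\cA_s)=f,\quad
(\cA_s)_{11}\ge\eps_0\Theta_{11},\quad \spr\cA_s^\circ(\varrho)<1 .
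\]
\end{proposition}

\begin{proof}
First let $\eps_1$ decrease to zero. Next move the first-column blocks below the
diagonal linearly from $A_1$ to $L$. The matrix is now block lower triangular, and
we vary only its first three diagonal blocks, which start at $(A_1,0,0)$. For
$\sigma\in[0,1]$, follow
\[
\bigl((1-\sigma)A_1+\sigma P_A,\ \ \sigma(I-(1-\sigma)N_A)^{-1}N_A,\ \ 0\bigr).
\]
Subtracted from $I$, the first two blocks are $(I-P_A)(I-(1-\sigma)N_A)$ and
$(I-(1-\sigma)N_A)^{-1}(I-N_A)$. The determinant is therefore constant, and we
arrive at $(P_A,N_A,0)$. Then exchange the fibres along
\[
\bigl((1-\sigma)P_A+\sigma P_B,\ \ I-(I-N_A)^{1-\sigma},\ \ I-(I-N_B)^{\sigma}\bigr).
\]
These blocks are nonnegative, because $1-(1-x)^\sigma$ has nonnegative
coefficients. The determinant is constant, because Lemma~\ref{lem:factor} gives
$\det(I-N_A)=\det(I-N_B)$. We arrive at $(P_B,0,N_B)$, and reverse the earlier
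steps for $B$, using the third block.

The first block always dominates $P_0$. Since $f$ has no zero in $[0,1)$, we have
$\spr\cA_s(1)\le1$. Either $\cA_s(1)$ is positive, or it is block triangular with
a positive first block and other diagonal blocks of spectral radius less than one.
In both cases $\spr\cA_s^\circ(1)<1$, and compactness provides $\varrho$.
\end{proof}

The matrices on this path may be reducible, so we perturb them. For small
$\eps>0$, set
\[
\cA_s'=\cA_s+\eps s(1-s)\Theta,\qquad
\delta_s=\frac{f-\det(I-\cA'_s)}{\det(I-(\cA'_s)^\circ)},\qquad
\cA''_s=\cA'_s-\delta_sE_{11}.
\]
The denominator is a unit of $W$, with $\delta_s\in t^mW$ and
$\|\delta_s\|=O(\eps)$ uniformly in $s$. The path $\cA''_s$ runs from $A_2$ to
$B_2$, and $\det(I-\cA''_s)=f$. Since $A_2$ and $B_2$ are full, there is $c_0>0$
with $\cA'_s\ge L_2+c_0\Theta$ for all $s$.

\subsection{Classes of signed matrices}

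Polynomial matrices near this path can have negative coefficients. We will attach
a strong shift equivalence class to them nonetheless. First we add an auxiliary
state $*$, which will let us write certain moves as commutators. For a small
rational $\eta>0$, put
\[
x=\eta\sum_{k=m-2}^{2m-3}t^k\,\one,\qquad
y=\eta\sum_{k=2}^{m+1}t^k\,\one^\top,\qquad
X^+=\begin{pmatrix}X-xy&x\\y&0\end{pmatrix}.
\]
If $X^+$ is a nonnegative polynomial matrix, sliding $x$ and deleting $*$ gives
$X^+\approx X$.

Let $\cJ$ consist of the matrices over $W$ whose entries are divisible by $t^m$,
except that for $i\ne*$ the entry $(i,*)$ need only be divisible by $t^{m-2}$, and
the entry $(*,i)$ by $t^2$. Put $L_3=L_2\oplus0$. The space $\cJ$ is closed under
products and under multiplication by $L_3$ on either side. If
$X\equiv L_2\pmod{t^m}$, then $X^+\in L_3+\cJ$.

\begin{definition}
A \emph{pair} $(X,N)$ consists of $X,N\in L_3+\cJ$ with $N\ge0$. It is
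\emph{positive} when the formal series $(I-N)^{-1}(X-N)$ is nonnegative. It is
\emph{stable} when all pairs close enough to it are positive.
\end{definition}

\begin{lemma}\label{lem:class}
Each positive pair of polynomial matrices has a class $\chi(X,N)$ for $\approx$,
with the following properties.
\begin{enumerate}
\item[(i)] If $N\le X$, then $\chi(X,N)$ is the class of $X$.
\item[(ii)] For every compact set of stable pairs, there is $\delta>0$ as follows.
Let $(X,N)$ and $(X',N')$ be polynomial pairs within $\delta$ of one point of the
set. Suppose that $I-X'$ is $I-X$ multiplied on one side by $I+\Xi$, where
$\Xi\in\cJ$ is polynomial, $\|\Xi\|<\delta$, and $\Xi$ is supported off the
diagonal in row $*$ or in column $*$. Then $\chi(X,N)=\chi(X',N')$.
\end{enumerate}
\end{lemma}
\begin{proof}See Section~\ref{pf:class}.\end{proof}

\begin{lemma}\label{lem:stable}
For suitable $\eps$ and $\eta$, there is a continuous path $\cN_s$ such that every
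$((\cA''_s)^+,\cN_s)$ is a stable pair. The endpoints $\cN_0\le A_2^+$ and
$\cN_1\le B_2^+$ are polynomial matrices.
\end{lemma}
\begin{proof}See Section~\ref{pf:stable}.\end{proof}

\subsection{Following the path by small moves}

Let $\cG$ be the group of $U\in SL_{\ell n}(W)$ with $U\equiv I\pmod{t^m}$.

\begin{lemma}\label{lem:lift}
The group $\Gamma$ is dense in $\cG$. There is a path $(U_s,V_s)$ in $\cG^2$ from
$(I,I)$ to $(U_*,V_*)$ with $U_s(I-A_2)V_s=I-\cA''_s$.
\end{lemma}
\begin{proof}See Section~\ref{pf:lift}.\end{proof}

A \emph{transvection of size $\zeta$} is a matrix $I+ab$, where $a$ is a column
over $t^{m-2}F[t]$ and $b$ is a row over $t^2F[t]$, with $ba=0$ and
$\|a\|,\|b\|<\zeta$.

\begin{lemma}\label{lem:small}
Let $U\in\Gamma$ and $\zeta>0$. One can pass from $I$ to $U$ by left
multiplications by transvections of size $\zeta$, staying within
$\|U-I\|+\zeta$ of $I$.
\end{lemma}
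\begin{proof}See Section~\ref{pf:small}.\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Apply Lemma~\ref{lem:class} to the path of Lemma~\ref{lem:stable}. Below,
``close'' and ``small'' are uniform in $s$. For a polynomial matrix
$X\equiv L_2\pmod{t^m}$ close to $\cA''_s$, put $\chi_s(X)=\chi(X^+,N)$, where
$N\in L_3+\cJ$ is any nonnegative polynomial matrix close to $\cN_s$. Taking
$\Xi=0$ in Lemma~\ref{lem:class}(ii) shows that $\chi_s(X)$ depends neither on $N$
nor on small changes of $s$. By Lemma~\ref{lem:class}(i), $\chi_0(A_2)$ is the
class of $A$, and $\chi_1(B_2)$ is the class of $B$.

Write $\mathsf C(a)=\left(\begin{smallmatrix}I&a\\0&1\end{smallmatrix}\right)$ and
$\mathsf R(b)=\left(\begin{smallmatrix}I&0\\b&1\end{smallmatrix}\right)$. For a
transvection $T=I+ab$, we have
\[
I-X^+=\mathsf C(-x)\bigl((I-X)\oplus1\bigr)\mathsf R(-y),\qquad
T\oplus1=\mathsf C(a)\mathsf R(b)\mathsf C(-a)\mathsf R(-b).
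\]
Multiplying $I-X$ by $T$ on the left thus multiplies $I-X^+$ on the left by
$\mathsf C(abx)(T\oplus1)$. On the right, the corresponding factor is
$(T\oplus1)\mathsf R(yab)$. For small $T$, each is a product of five factors
covered by Lemma~\ref{lem:class}(ii). So small transvections preserve $\chi_s$.

By Lemma~\ref{lem:small}, $\chi_s$ is then preserved when $I-X$ is replaced by
$U(I-X)V$ with $U,V\in\Gamma$ close to $I$. For the right factor, we use
$(I+ab)V=V\bigl(I+(V^{-1}a)(bV)\bigr)$ to turn left steps into right steps.

Take a fine subdivision $0=s_0<\dots<s_p=1$. Approximate $(U_{s_j},V_{s_j})$
closely by $(U^{(j)},V^{(j)})\in\Gamma^2$, with equality at both ends. Define
$X_j$ by $I-X_j=U^{(j)}(I-A_2)V^{(j)}$. Then $X_j$ is close to $\cA''_{s_j}$, and
consecutive matrices differ by elements of $\Gamma$ close to $I$. Hence
$\chi_{s_j}(X_j)$ is constant in $j$. Since $X_0=A_2$, and $X_p=B_2$ by
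\eqref{eq:algebraic}, we conclude that $A\approx B$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:moves}}\label{pf:moves}

For constant matrices, each of the following is one step $RS\leftrightarrow SR$:
merging two states with equal rows by adding their columns; the transposed
operation; a positive diagonal conjugation; and deleting a state with a zero row
or column.

Writing a monomial as a sum of two replaces a subdivided edge by two parallel
ones, which can be merged again starting from their end. So the class of
$A^\sharp$ does not depend on how entries are cut into monomials. The same merging
undoes (M1). The moves (M3) and (M4) are immediate.

For a left slide, we may assume that $p$ is a monomial. Use (M1) to create a copy
$j'$ of $j$ whose only incoming edge is $p$. Apply transposed splittings at $j'$,
and then at the subdividing states of $p$ from last to first. Every edge leaving
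$j'$ now has its own copy of $p$. After a diagonal conjugation, this is the
subdivided graph of the new matrix. If no edge leaves $j$, we delete $j'$ and the
subdividing states instead. Right slides follow by transposition. \qed

\subsection{Proof of Lemma~\ref{lem:diff}}\label{pf:diff}

Let $X$ be a polynomial matrix, $M=I-X$, and let $G$ be constant and invertible.
The matrix $G\oplus(\det G)^{-1}$ is elementary over $F$, and $c$ vanishes on
constants. So conjugation of $M$ by $G$ is an equivalence, with differential
\[
c(G^{-1},M)=\tr\bigl(dG\,G^{-1}\,DX\,(I-X)^{-1}\bigr).
\]
This proves (iv). For $X=tA$ and a frame $G$, it equals
$\sum_k\theta_k(A,G)t^k$. The block $I-tT$ is then removed by unipotent triangular
operations, whose differential is zero. Doing the same for $B$ proves (i).

For (ii), multiply $M\oplus1$ on the left by
$\left(\begin{smallmatrix}I&-C\\0&1\end{smallmatrix}\right)$. The differential is
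zero, since the last row of $D(M\oplus1)$ is zero. Then conjugate by the integer
matrix that adds row $i$ to the last row, which again contributes zero.

For (iii), $c(e_{ij}(p),I-A)=-dp\,\bigl(DA\,(I-A)^{-1}\bigr)_{ji}$. The last
factor is supported on the lengths of paths from $j$ to $i$. \qed

\subsection{Proof of Lemma~\ref{lem:factor}}\label{pf:factor}

Put $\hat A=(I-P_0)^{-1}(A_1-P_0)$, so that $I-A_1=(I-P_0)(I-\hat A)$. The matrix
$P_0^\sharp$ is primitive, and $A_1-P_0$ is full and divisible by $t^m$. By the
Perron--Frobenius theorem, there are $\nu<1$ and $c,C>0$ such that every entry of
the coefficient $\hat A_k$ lies in $[c\nu^k,C\nu^k]$ for $k\ge m$. The earlier
coefficients vanish.

The positive matrix $\hat A(1)$ fixes $h_A$, so it has a positive left fixed
vector $\pi$ with $\pi\one=1$. The row
\[
w=\frac{\pi(I-\hat A)}{1-z}=\sum_{k\ge0}z^k\sum_{j>k}\pi\hat A_j
\]
has positive coefficients of order $O(\nu^k)$. For small $\beta>0$, the matrix
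$N_A=\hat A-\beta z^m\one w$ is therefore nonnegative, and $\spr N_A(1)<1$. We have
\[
I-N_A=\Bigl(I+\frac{\beta z^m}{1-z}\one\pi\Bigr)(I-\hat A).
\]
The first factor has inverse $I-\gamma\one\pi$, where
$\gamma=\beta z^m/(1-z+\beta z^m)$. So the factorization holds with
\[
P_A=P_0+\gamma\,(I-P_0)\one\pi .
\]

Choose $\xi<1$ such that $P_0(1/\xi)\one\le\one$, and require
$\beta\le\xi^{m-1}(1-\xi)$. The coefficients $a_k$ of $1/(1-z+\beta z^m)$ satisfy
$a_k=a_{k-1}-\beta a_{k-m}$. Induction gives $a_k\ge\xi a_{k-1}>0$ for $k\geq 1$.
Hence $a_{k-j}\le\xi^{-j}a_k$, which shows that $\gamma(I-P_0)\one\ge0$. By
Pringsheim's theorem, $\gamma$ converges beyond $|z|=1$, since its denominator has
no zero in $[0,1]$.

Use the same $\beta$ for $B_1$. A convex combination $P$ of $P_A$ and $P_B$ has the
same form with another probability vector $\pi$. Hence
$\det(I-P)=(1-\gamma)\det(I-P_0)$. \qed

\subsection{Proof of Lemma~\ref{lem:class}}\label{pf:class}

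A \emph{certificate} for $(X,N)$ consists of nonnegative polynomial matrices
$Y,Z\in\cJ$ with
\[
I-X=(I-N)(I-Y)-Z .
\]
Elements of $\cJ$ are divisible by $t^2$, so a certificate gives a nonnegative
polynomial matrix
\[
\mathsf B=\begin{pmatrix}N&Z/t\\tI&Y\end{pmatrix}.
\]
For $0\le P\le Z$, sliding the edges $P/t$ on the right and on the left gives,
respectively,
\begin{align}
(N,Y,Z)&\mapsto(N,\ Y+P,\ Z-P+NP),\label{eq:m1}\\
(N,Y,Z)&\mapsto(N+P,\ Y,\ Z-P+PY).\label{eq:m2}
\end{align}
Both keep $X$ and the class of $\mathsf B$.

Let $(X,N)$ be positive, and put $Y_\infty=(I-N)^{-1}(X-N)$. For large $K$, the
choice $Y=(Y_\infty)_{\le K}$ gives $Z=NY-(NY)_{\le K}\ge0$. So certificates exist.
Any certificate satisfies $Y_\infty-Y=(I-N)^{-1}Z$. Applying \eqref{eq:m1}
repeatedly, with $P$ the lowest-degree term of $Z$, therefore leads to
$(Y_\infty)_{\le K}$ for every large $K$. We may thus define $\chi(X,N)$ as the
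class of $\mathsf B$.

If $N\le X$, take $Y=0$ and apply \eqref{eq:m2} with $P=Z$. Deleting the second
block leaves $X$. This proves (i).

For (ii), all pairs within a fixed distance of the compact set are positive. The
pairs used below lie within $O(\delta)$ of it, so they are positive for small
$\delta$.

We first change $N$. Let $P\ge0$ be a small polynomial element of $\cJ$. A
certificate $(Y,Z)$ for $(X-P,N)$ gives the certificate $(Y,Z+P)$ for $(X,N)$. By
\eqref{eq:m2}, $\chi(X,N)=\chi(X,N+P)$. Comparing $N$ and $N'$ with their
coefficientwise maximum settles the case $\Xi=0$.

In general, $I+\Xi=(I+\Xi_-)^{-1}(I+\Xi_+)$, and the two factors commute, where
$\Xi_\pm$ are the positive and negative parts of $\Xi$. So we may assume
$\Xi\ge0$.

For a left multiplication, first replace $N$ by $N+\Xi$. Sliding the edges $\Xi$
on the left in the upper left block of $\mathsf B$ then gives a certificate for
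$(X',N+\Xi N)$.

For a right multiplication, positivity of $(X-(I-N)\Xi,N)$ says that
$Y_\infty\ge\Xi$. We may thus choose $Y\ge\Xi$. Sliding these edges on the right
in the lower right block gives the certificate $(Y-\Xi+Y\Xi,\ Z+Z\Xi)$ for
$(X',N)$. In both cases the case $\Xi=0$ concludes. \qed

\subsection{Proof of Lemma~\ref{lem:stable}}\label{pf:stable}

The series counting first returns to state $1$ in $\cA_s$ is
$1-f/\det(I-\cA_s^\circ)$. It equals one at $z=1$, so it exceeds one at
$z=\varrho$. By compactness, there are a rational $0<\mu<1$ and $K\ge3m$ such that
the first return series of $\mu^3(\cA_s)_{\le K}$ exceeds one at $\varrho$ for all
$s$. These choices do not involve $\eps$.

Given $\eps$, choose $\eta$ so small that $xy\le(1-\mu)(\cA'_s-L_2)$ for all $s$.
Put
\[
\cK_s=(\cA'_s)^+-L_3\ge0,\qquad \cN_s=L_3+\mu\cK_s .
\]
The endpoints are as required. Fix $s$, and put
\[
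N^-=L_3+\mu^2(\cK_s)_{\le K},\qquad Q=(1-\mu)(\cK_s)_{\le K},\qquad
Y^0=(I-N^-)^{-1}Q .
\]
Write $Y^0_{ij,k}$ for the coefficient of $z^k$ in $Y^0_{ij}$.

We first bound these coefficients from below. Away from $*$, we have
$N^-\ge\mu^3(\cA_s)_{\le K}$. For the latter matrix, the series counting closed
paths at $1$ has radius of convergence less than $\varrho$. So for some $k_0$,
those of length $k_0$ have total weight greater than $\varrho^{-k_0}$. This remains
true for nearby $s$. Any $k\ge m$ is a multiple of $k_0$ plus a number in
$[m,m+k_0)$, and that number is a sum of lengths of loops in $\eps_0\Theta_{11}$.
By compactness,
\[
Y^0_{11,k}\ge c_1\varrho^{-k}\qquad(k\ge m),
\]
with $c_1>0$ independent of $s$, $\eps$ and $\eta$. We fix $\eps$ so that
$\|\delta_s\|<c_1/2$ for all $s$.

For every position $(i,j,k)$ allowed in $\cJ$, the edges of $\Theta$, $x$ and $y$
provide a path of length $k$ from $i$ to $j$. Hence $Y^0_{ij,k}>0$. Routing long
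paths through state $1$ gives $Y^0_{ij,k}\ge c_2\varrho^{-k}$ at all these
positions, for some $c_2>0$.

Now let $(X,N)$ be close to $((\cA''_s)^+,\cN_s)$. Then $N\ge N^-$. Also
$X-N\ge Q-F^0$, where $F^0\ge0$ lies in $\cJ$ and is the sum of $|\delta_s|E_{11}$
and a matrix of small norm. Consequently,
\[
\sum_{i,j,k}F^0_{ij,k}/Y^0_{ij,k}<1 .
\]
For each fixed $(i,j,k)$, we have
\[
Y^0_{ij,k}\,(I-N)^{-1}z^kE_{ij}\le(I-N)^{-1}Q .
\]
Indeed, the left side counts $N$-paths ending at $i$, followed by a path of length
$k$ counted in $Y^0_{ij}$. A concatenation determines its two parts, because $k$ is
fixed. Summing with the weights $F^0_{ij,k}/Y^0_{ij,k}$ gives
$(I-N)^{-1}F^0\le(I-N)^{-1}Q$. So $(X,N)$ is positive. \qed

\subsection{Proof of Lemma~\ref{lem:lift}}\label{pf:lift}

The substitution $t\mapsto\sigma t$, $0\le\sigma\le1$, shows that $\cG$ is path
connected. It is thus generated by any neighbourhood of $I$. By Gaussian
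elimination, an element near $I$ is a product of matrices $e_{ij}(p)$ with
$p\in t^mW$ and of blocks $\diag(u,u^{-1})$ with $u=1+p$. Moreover,
\[
\diag(u,u^{-1})=e_{12}(1)e_{21}(p)e_{12}(-1)\,e_{12}(p/u)\,e_{21}(-up).
\]
Approximating the parameters in $t^mW$ by elements of $t^mF[t]$ proves density.

Write $M_s=I-\cA''_s$. The matrix $M_s(1)$ is singular and $M_s^\circ(1)$ is
invertible. So the kernel of $M_s(1)$ is spanned by a continuous vector $h_s$ with
first coordinate one. The vectors $h_0,h_1$ are positive, and
$V_*(1)h_1\in\R_{>0}h_0$.

By evaluation at $z=1$, the group $\cG$ acts on the sphere of rays in
$\R^{\ell n}$. The elements $\exp(z^m\Sigma)$, with $\Sigma$ real and
skew-symmetric, show that the action is transitive and has local sections. The
orbit map is thus a fibre bundle over a simply connected sphere, with path
connected total space. Hence the stabilizer $\mathcal H$ of the ray of $h_0$ is
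path connected.

The vector $h_s$ is never opposite to $h_0$. So there is a continuous
skew-symmetric $\Sigma_s$ with $\Sigma_0=0$ and $e^{\Sigma_s}h_s\in\R_{>0}h_0$.
Choose a path $V'_s$ in $\mathcal H$ from $I$ to $V_*\exp(-z^m\Sigma_1)$, and set
\[
V_s=V'_s\exp(z^m\Sigma_s),\qquad U_s=M_sV_s^{-1}\adj(M_0)/f .
\]
The columns of $\adj M_0(1)$ are multiples of $h_0$, and $V_s(1)^{-1}h_0$ is a
multiple of $h_s$. The numerator of $U_s$ therefore vanishes at $z=1$. Division by
$1-z$ is continuous on such elements of $W$, because $\varrho>1$. Hence $U_s$ is a
continuous path over $W$. It has determinant one and is congruent to $I$ modulo
$t^m$. Finally $U_0=I$, and $U_1=U_*$ by \eqref{eq:algebraic}. \qed

\subsection{Proof of Lemma~\ref{lem:small}}\label{pf:small}

By the definition of $\Gamma$, the matrix $U$ is a finite product of factors
$I+p\,uv$, where $p\in t^mF[t]$ and the polynomial column $u$ and row $v$ satisfy
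$vu=0$. Cut each factor into $q^2$ equal factors $I+q^{-2}p\,uv$. Call the
resulting factors $T_1,T_2,\dots$, and put $\Pi_j=T_1\cdots T_j$.

A superscript $\sigma$ denotes the substitution $t\mapsto\sigma t$, for rational
$\sigma\in[0,1]$. We have $U^0=I$, $U^1=U$ and $\|U^\sigma-I\|\le\|U-I\|$. The
matrices $\Pi_j^\sigma$ and their inverses are bounded and equicontinuous in
$\sigma$, uniformly in $j$ and $q$. So when $\sigma'$ is close to $\sigma$, the
sequence
\[
\Pi_j^{\sigma'}(\Pi_j^{\sigma})^{-1}U^\sigma,\qquad j=0,1,2,\dots,
\]
runs from $U^\sigma$ to $U^{\sigma'}$ and stays within $\zeta/2$ of $U^\sigma$.

Consecutive terms differ on the left by
$(hT_j^{\sigma'}h^{-1})(hT_j^{\sigma}h^{-1})^{-1}$, where
$h=\Pi_{j-1}^{\sigma'}$. Each of these two factors has the form $I+ab$ with
$a=\pm q^{-1}t^{-2}p\,hu$ and $b=q^{-1}t^2\,vh^{-1}$, after the relevant
substitution in $p,u,v$. For large $q$ they are transvections of size $\zeta$, and
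the intermediate products stay within $\zeta$ of $U^\sigma$. Concatenating these
sequences over a fine rational subdivision of $[0,1]$ proves the lemma. \qed

\end{document}
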